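\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Sup-norms on ball quotients]{The Riemann hypothesis and sup-norms of automorphic forms on ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Hecke cusp form with Laplace eigenvalue $\lambda$ for the unitary group of a Hermitian form of signature $(1,n)$. Suppose that $\phi$ is tempered, and square-integrable at one split prime. We show that the generalized Riemann hypothesis implies $\|\phi|_\Omega\|_\infty\ll\lambda^{n^2/(2n+2)+\varepsilon}$ on compact sets $\Omega$. For Maa{\ss} forms this saves $(n-1)/(4n+4)$ over the convexity exponent. As $n$ grows, the saving tends to $1/4$, the gap predicted by the purity conjecture. On arithmetic surfaces the same argument gives the conditional bound $\lambda^{1/6+\varepsilon}$.
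\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

An $L^2$-normalized Maa{\ss} form with Laplace eigenvalue $\lambda$ on a quotient of a symmetric space $X$ of rank $r$ is $O(\lambda^{(\dim X-r)/4})$ on compact sets \cite{Sa}. For Hecke eigenforms on congruence quotients there are two standard predictions beyond this convexity bound. The \emph{subconvexity conjecture} asks for some saving $\delta>0$ in the exponent. Sarnak's \emph{purity conjecture} \cite{Sa} says that the true exponents are smaller multiples of $1/4$, so that $\delta=1/4-\varepsilon$ should be admissible. In rank one this would mean
\begin{equation}\label{gap}
\|\phi|_\Omega\|_\infty\ll\lambda^{(\dim X-2)/4+\varepsilon}.
\end{equation}
No better bound can hold for all forms. Theta lifts reach this exponent on real hyperbolic manifolds of dimension three \cite{RS} and of higher odd dimension \cite{BrM}.

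Much is known about the first prediction. Iwaniec and Sarnak \cite{IS} obtained $\delta=1/24$ on arithmetic surfaces. Blomer and Maga \cite{BM} proved subconvexity on ${\rm PGL}(n)$ for every $n$; their saving was quantified as $\delta\gg n^{-cn^6}$ in \cite{Gi}, and non-spherical forms are treated in \cite{BHMM}. Marshall \cite{Mar} covered nearly all groups that are quasi-split at infinity. His theorem excludes complex hyperbolic $n$-space for $n\geq2$ and real hyperbolic $n$-space for $n\geq4$, where the stabilizer of a point is too large for the usual amplifier. See \cite{Hou,FS} for recent progress on related problems for such spaces. All of these papers use amplification, and the resulting sup-norm bounds are far from a saving of $1/4$.

This article concerns the second prediction. We show that in high dimension the Riemann hypothesis very nearly implies \eqref{gap} for a large class of forms.

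Let $F$ be a totally real number field with a distinguished real place $w_0$. Let $E$ be either $F$ or a totally imaginary quadratic extension of $F$, and put $d=[E:F]$. Let $n\geq2$, and let $V$ be a quadratic or Hermitian space of dimension $n+1$ over $E$ that has signature $(1,n)$ at $w_0$ and is positive definite at the other real places. Put $G={\rm SO}(V)$ if $d=1$ and $G={\rm U}(V)$ if $d=2$. The positive lines in $V_{w_0}$ form a real or complex hyperbolic space $X$ of real dimension $dn$. Let $K_\infty$ be the identity component of the stabilizer in $G(F_\infty)$ of a point $o\in X$. Fix a compact open subgroup $K\subseteq G(\A_f)$ and a compact set $\Omega\subseteq G(F)\backslash G(\A)$. If $F\neq\mathbb{Q}$, then $\Omega$ can be the whole quotient.

By a \emph{Hecke cusp form} we mean a $K$-invariant vector $\phi$ of norm $1$ in an irreducible cuspidal automorphic representation $\pi$ of $G$, such that $K_\infty$ acts on $\phi$ by a character. We require this character to be trivial on the centre and on the compact factors of $G(F_\infty)$. Then $\phi$ is a section of a line bundle and an eigenfunction of the Laplacian $\nabla^*\nabla$. We call the eigenvalue $\lambda$ and assume $\lambda\geq1$. The trivial character gives Maa{\ss} forms. Holomorphic sections of the $k$-th power of the canonical bundle have $\lambda\asymp k$.

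By GRH we mean the Riemann hypothesis for Hecke, Rankin--Selberg, Asai and ${\rm GL}(2)$ adjoint $L$-functions over number fields.

\begin{theorem}\label{thm1}
Let $G={\rm U}(V)$ and assume GRH. Let $\phi$ be a Hecke cusp form such that $\pi$ is tempered at all places, and square-integrable modulo the centre at some finite place that splits in $E$. Then
$$\|\phi|_\Omega\|_\infty\ll\lambda^{\frac{\dim X-2}{4}+\frac{1}{2n+2}+\varepsilon}=\lambda^{\frac{n^2}{2n+2}+\varepsilon}$$
for every $\varepsilon>0$. The implied constant depends only on $V$, $K$, $\Omega$ and $\varepsilon$.
\end{theorem}

For Maa{\ss} forms the saving is
$$\delta=\frac14-\frac1{2n+2},$$
which \emph{increases} with the dimension. For holomorphic forms of large weight $k$, temperedness follows from the condition at the split place (as in Lemma \ref{tempered} below). In that case GRH is the only conjecture assumed, and the local bound $k^{n/2}$ improves to $k^{n^2/(2n+2)+\varepsilon}$.

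The case $d=1$, $n=2$ comprises the modular surface and the Shimura curves. Here no condition at a split place is needed.

\begin{theorem}\label{thm2}
Let $G={\rm SO}(V)$ with $\dim V=3$ and assume GRH. Every Hecke cusp form with $\pi$ tempered at all places satisfies
$$\|\phi|_\Omega\|_\infty\ll\lambda^{1/6+\varepsilon}.$$
In particular, holomorphic forms of weight $k$ are $O(k^{1/6+\varepsilon})$ on $\Omega$.
\end{theorem}

For comparison, the method of \cite{IS} leads to $\lambda^{3/16+\varepsilon}$ when the amplifier is assumed to have its expected size. The exponent $1/6$ is known for Eisenstein series \cite{Bl}. In the weight aspect, Khayutin and Steiner \cite{KS} proved $k^{1/4+\varepsilon}$ unconditionally over $\mathbb{Q}$.

Both theorems come from an unconditional inequality, Proposition \ref{main}, which holds for real and complex hyperbolic spaces of every dimension. On real hyperbolic $n$-space it reduces the bound
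$$\|\phi|_\Omega\|_\infty\ll\lambda^{\frac{n-2}4+\frac1{2n+2}+\varepsilon}$$
to a Lindel\"of estimate for periods. To derive that estimate from GRH one would need in particular the Ichino--Ikeda conjecture for orthogonal groups \cite{II}; see \cite{MW} for recent work towards it.

The results have clear limits. Theorems \ref{thm1} and \ref{thm2} are conditional, and the subconvex bounds for $L$-functions that we know of are much too weak to replace GRH. The exponent misses \eqref{gap} by $1/(2n+2)$. The theta lifts that make \eqref{gap} sharp do not satisfy our hypotheses, and we do not claim that the exponent is optimal for the forms that do. Finally, the method gives nothing new on ${\rm PGL}(n)$ for $n\geq3$.

\subsection{Special points and periods}

A central idea of Blomer and Maga \cite{BM} is to exchange the point at which $\phi$ is evaluated for a rational point of controlled height. They use the exchange to count Hecke returns. We also move to a rational point, but we then use a period formula, and there is no amplifier. Let us describe the argument for $d=2$ and $F=\mathbb{Q}$, writing $T=\lambda^{1/2}$.

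\emph{Step 1.} An integral vector $v\in V$ of norm $D>0$ defines a special point of $X$. Its stabilizer $H$ is a definite unitary group in $n$ variables. The adelic orbit of $H$ is a finite set of $h\ll D^{n+\varepsilon}$ special points.

\emph{Step 2.} We expand $\phi$ on this set into automorphic forms $\sigma$ on $H$. The squares of the coefficients are multiples of $L(1/2,\pi\times\sigma)$, by the Ichino--Ikeda formula for unitary groups \cite{BLZZ,BCZ}. Under GRH the mean of $|\phi|^2$ over the set is therefore $O((\lambda D)^\varepsilon)$. Dropping all points but one gives $|\phi(v)|^2\ll\lambda^\varepsilon D^{n+\varepsilon}$.

\emph{Step 3.} A typical $x\in X$ lies within one wavelength $1/T$ of a special point with $D\ll T^{2n/(n+1)}$. This gives $|\phi(x)|^2\ll T^{2n^2/(n+1)+\varepsilon}$. For an atypical $x$, Dirichlet's theorem provides a special point that is further away but has smaller $D$. We then apply Step 2 to the sphere around $v$ through $x$. The gain from $D$ compensates for the size of this sphere.

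It is important that Step 2 be completely uniform, since we have no control over the vector produced by Dirichlet's theorem. In particular $D$ may be divisible by high powers of split, inert or ramified primes, and the local integrals in the period formula are then very ramified. We do not evaluate them. Instead we observe that the main part of such an integral is controlled by a submatrix of a spherical Hecke operator on the larger group $G$, whose norm is easy to bound. This is Lemma \ref{local}, and it loses only $D^\varepsilon$.

The relation between values at special points and periods goes back to \cite{RS,Sa}, and it is well known that the Lindel\"of hypothesis bounds a form at a \emph{fixed} CM point. Restriction norms on fixed submanifolds have been studied by means of Parseval's identity and period formulas in \cite{LLY,BC}, among other places. What we add is uniformity in the special point and in the vector, and the observation that this uniformity controls every point of $X$.

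\section{The period inequality}\label{sec2}

We first fix some notation. Write $\langle\cdot,\cdot\rangle$ for the form on $V$ and $Q(x)=\langle x,x\rangle$. Put
$$\kappa=\dim_FV-2=d(n+1)-2,$$
and note that $\kappa\geq\dim X-1$. An $\mathcal{O}_E$-lattice is \emph{maximal} if it is maximal among the lattices on which $Q$ takes integral values. Fix a maximal lattice $\Lambda\subseteq V$. After shrinking $K$ we may assume that $K=\prod_\p K_\p$ and that $K$ preserves $\Lambda$. Let $S$ be a finite set of finite places of $F$ such that every $\p\notin S$ is odd and unramified in $E$, the lattice $\Lambda_\p$ is self-dual, and $K_\p$ is its full stabilizer. Implied constants may depend on these data, on $\Omega$, and on $\varepsilon$ and $\eta$ where they occur.

By Bernstein's uniform admissibility theorem \cite{Ber}, the $K$-invariant vectors of $\pi$ on which $K_\infty$ acts by a given character form a space of bounded dimension. All of them have the same Laplace eigenvalue. Hence we may assume that $\phi$ is a pure tensor.

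We call $v\in\Lambda$ \emph{special} if $Q(v)$ is totally positive. To such a vector we attach
\begin{itemize}
\item the point $z_v\in X$ that it spans, and the integer $D=N_{F/\mathbb{Q}}Q(v)$;
\item the space $W=v^\perp$ and the stabilizer $H={\rm SO}(W)$ or ${\rm U}(W)$ of $v$;
\item the groups $K_{H,\p}=H(F_\p)\cap K_\p$ and $K_H=\prod_\p K_{H,\p}$;
\item the set $S_v$ consisting of $S$, the real places and the primes dividing $Q(v)$.
\end{itemize}
The group $H_\infty=H(F_\infty)$ is compact and connected, and $[H]=H(F)\backslash H(\A)$ is compact. We normalize Haar measures so that $[H]$ and $G(F)\backslash G(\A)$ have volume $1$. We factor the measure on $H(\A)$ so that $\vol(K_{H,\p})=1$ for $\p\notin S_v$. We will often use that $C^{|S_v|}\ll D^\varepsilon$ for every constant $C$.

For an irreducible representation $\tau$ of $H_\infty$, let $|\tau|$ be $1$ plus its Casimir eigenvalue, taken with respect to the positive definite form $-{\rm tr}(Y^2)$ on the Lie algebra.

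Let $\pi$ be tempered, and let $\sigma\subseteq L^2([H])$ be irreducible with $\sigma^{K_H}\neq0$. If $\sigma$ is tempered, we let $\cL(\pi,\sigma)\in[0,\infty]$ be the least constant such that
\begin{equation}\label{period}
\Bigl|\int_{[H]}\Phi(h)\psi(h)\,dh\Bigr|^2\leq\cL(\pi,\sigma)\prod_{w\in S_v}\Bigl|\int_{H(F_w)}\langle h\Phi_w,\Phi_w\rangle\langle h\psi_w,\psi_w\rangle\,dh\Bigr|
\end{equation}
for all smooth $\Phi=\otimes\Phi_w\in\pi^K$ and $\psi=\otimes\psi_w\in\sigma^{K_H}$ whose local components have norm $1$. The local integrals converge absolutely \cite{II,Ha}. If $\sigma$ is not tempered, we put $\cL(\pi,\sigma)=0$ when the left side of \eqref{period} always vanishes, and $\cL(\pi,\sigma)=\infty$ otherwise. For $0<\eta\leq1$ define
$$\cL_\eta(\pi)=\sup_{v,\sigma}\frac{\cL(\pi,\sigma)}{(D|\sigma_\infty|)^\eta}.$$
In the next three sections we bound $\phi$ in terms of $\cL_\eta(\pi)$ without assuming any conjecture. In the last section we express $\cL(\pi,\sigma)$ through $L$-values.

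\section{Auxiliary lemmas}

The first lemma is a form of Dirichlet's approximation theorem.

\begin{lemma}\label{dirichlet}
Let $x$ lie in a fixed compact subset of $X$, and let $Y$ be sufficiently large. Then there are a special vector $v$ and a real number $a$ with
$$1\ll a\ll Y,\qquad D\leq a^2,\qquad\dist(x,z_v)\ll a^{-1}Y^{-1/n}.$$
\end{lemma}

\emph{Proof.} Let $x_0\in V_{w_0}$ span the line $x$, with $Q(x_0)=1$. Write the $w_0$-component of $v\in V\otimes_{\mathbb{Q}}\mathbb{R}$ as $\alpha x_0+v'$ with $v'\perp x_0$, and put $\|v'\|^2=-Q(v')$. The conditions
$$|\alpha|\leq CY,\qquad\|v'\|\leq Y^{-1/n},\qquad Q(v_w)\leq1\quad(w\neq w_0)$$
define a symmetric convex body whose volume is a constant multiple of $C^d$. For a suitable constant $C$ it contains a non-zero $v\in\Lambda$, by Minkowski's theorem.

The non-zero vectors of $\Lambda$ that satisfy the third condition have $w_0$-components bounded away from $0$, because $\Lambda$ is discrete and injects into $V_{w_0}$. Since $x$ lies in a compact set and $Y$ is large, we obtain $a:=|\alpha|\gg1$ and $\|v'\|\leq a/2$. Hence $0<Q(v_{w_0})\leq a^2$, so $v$ is special and $D\leq a^2$. Finally $\dist(x,z_v)\ll\|v'\|/a$. \qed

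\medskip

The function $|\phi|^2$, restricted to $G(F_\infty)$, descends to $G(F_\infty)/K_\infty$. This space consists of one or two copies of $X$.

\begin{lemma}\label{mean}
Let $u=|\phi|^2$ on one of these copies, and let $r=\lambda^{-1/2}$. Then
$$u(x)\ll r^{-\dim X}\int_{\dist(y,x)\leq r}u(y)\,dy.$$
Moreover, $\|\pi(Z)\phi\|\ll\lambda$ for $Z$ in a bounded subset of ${\rm Lie}\,G(F_\infty)$.
\end{lemma}

\emph{Proof.} Let $Z_1,\dots,Z_{dn}$ be an orthonormal basis of the Cartan complement of ${\rm Lie}\,K_\infty$, so that $\sum_iZ_i^2\phi=-\lambda\phi$. Then
$$\sum_iZ_i^2|\phi|^2=2\sum_i|Z_i\phi|^2-2\lambda|\phi|^2\geq-2\lambda|\phi|^2.$$
Thus $u(y)e^{t\sqrt{2\lambda}}$ is subharmonic on $X\times\mathbb{R}$. The mean value inequality on a ball of radius $r$ gives the first claim.

For the second, we have $\sum_i\|Z_i\phi\|^2=\lambda$. The commutator $[Z_i,Z_j]$ acts on $\phi$ by a scalar of absolute value
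$$|\langle[Z_i,Z_j]\phi,\phi\rangle|\leq2\|Z_i\phi\|\,\|Z_j\phi\|\leq2\lambda.$$
The $Z_i$ and their commutators span the Lie algebra modulo the centre and the compact factors, and the latter act trivially. \qed

\medskip

Let $\nu=\vol(H_\infty K_H)$, and let $h_v=|H(F)\backslash H(\A_f)/K_H|$ be the class number.

\begin{lemma}\label{volume}
The fibres of $H_\infty K_H\to[H]$ have bounded cardinality, and
$$h_v\ll\nu^{-1}\ll D^{\kappa/2+\varepsilon}.$$
\end{lemma}

\emph{Proof.} We have
\begin{equation}\label{classes}
[H]/K_H=\bigsqcup_{i=1}^{h_v}\Gamma_i\backslash H_\infty
\end{equation}
with finite groups $\Gamma_i\subseteq G(F)$. Their orders are bounded, by Minkowski's theorem on finite groups of rational matrices. This proves the first claim. Since $1=\sum_i\nu/|\Gamma_i|$, it also gives $h_v\ll\nu^{-1}$.

The remaining bound is a version of Siegel's mass formula. Put $m=\dim_FV=\kappa+2$. Fix an invariant $F$-rational volume form on $G$, and equip the quadric $G/H=\{x:Q(x)=Q(v)\}$ with the invariant form $dx/dQ$. Their quotient is an invariant $F$-rational volume form on $H$. In this proof only, we use the local measures given by these forms.

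Multiplying $v$ by $t$ multiplies $dx/dQ$ by $t^\kappa$. At a real place $w$ the group $G(F_w)$ is transitive on vectors of given positive norm. Therefore $\vol(H(F_w))=c_w|Q(v)|_w^{-\kappa/2}$ with $c_w$ independent of $v$, and the real places contribute $\asymp D^{-\kappa/2}$.

At a finite place $\p$ of norm $q$ we have
$$\vol(K_{H,\p})=\vol(K_\p)/\vol(K_\p v).$$
Write $v=\varpi^jv_1$, where $\varpi$ is a uniformizer of $F_\p$ and $v_1\in\Lambda_\p\setminus\p\Lambda_\p$. Then $\vol(K_\p v)=q^{-j\kappa}\vol(K_\p v_1)$. This is at most the measure of
$$\{x\in\Lambda_\p\setminus\p\Lambda_\p:Q(x)=Q(v_1)\}.$$
For $\p\in S$ that measure is $O(1)$, because $dQ$ does not vanish on the compact set $\Lambda_\p\setminus\p\Lambda_\p$. For $\p\notin S$ it equals $q^{1-m}$ times the number of non-zero solutions modulo $\p$, which is again $O(1)$. If moreover $\p\nmid Q(v)$, it is $1+O(q^{-2})$ for $m\geq4$. For $m=3$ it is then $1+\chi_v(\p)/q$, where $\chi_v$ is the quadratic character of the splitting field of the torus $H$.

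The Tamagawa number of $H$ is $2$ \cite{We}. If $m\geq4$, the Tamagawa measures of $G$ and $H$ have the same convergence factors, and multiplying the local estimates gives $\nu\gg D^{-\kappa/2-\varepsilon}$. If $m=3$, the convergence factors of $H$ are $L_\p(1,\chi_v)$. They absorb the terms $1+\chi_v(\p)/q$ at the cost of a factor $L(1,\chi_v)\ll D^\varepsilon$. \qed

\medskip

The lattice $\Lambda_\p\cap W_\p$ can be far from maximal. The next lemma compares it with a maximal one. Let $k={\rm ord}_\p Q(v)$. Choose a maximal lattice $M\subseteq W_\p$ containing $\Lambda_\p\cap W_\p$, let $K'\subseteq H(F_\p)$ be its stabilizer, and put $\Lambda'=\mathcal{O}_{E,\p}v\oplus M$.

\begin{lemma}\label{lattice}
There is an integer $1\leq\ell\ll k+1$ such that $\p^\ell\Lambda_\p\subseteq\Lambda'\subseteq\p^{-\ell}\Lambda_\p$, and such that $K_{H,\p}$ contains every element of $K'$ acting trivially on $M/\p^\ell M$.
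\end{lemma}

\emph{Proof.} There is a positive integer $c$, depending only on $E$, such that $c\langle\cdot,\cdot\rangle$ is integral on every lattice on which $Q$ is integral. For $x\in\Lambda_\p$, the vector $cQ(v)x-c\langle x,v\rangle v$ lies in $\Lambda_\p\cap W_\p$. Hence $cQ(v)\Lambda_\p\subseteq\Lambda'$. Since $Q$ is integral on $\Lambda'$, it follows that $c^2Q(v)\Lambda'$ is contained in the dual of $\Lambda_\p$. This gives the two inclusions with some $\ell_0\ll k+1$ in place of $\ell$.

If $h\in K'$ is trivial on $M/\p^\ell M$, then $(h-1)\Lambda'\subseteq\p^\ell\Lambda'$, and so $(h-1)\Lambda_\p\subseteq\p^{\ell-2\ell_0}\Lambda_\p$. Thus $h\in K_\p$ for a suitable $\ell=2\ell_0+O(1)$. \qed

\section{The local integrals}

We recall three facts about the Harish-Chandra function $\Xi_L$ of a reductive $p$-adic group $L$ with a special maximal compact subgroup $K_L$. For $a$ in a maximal split torus adapted to $K_L$, let $\delta_L(a)$ be the product of those absolute values of eigenvalues of $\Ad(a)$ that exceed $1$.

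\begin{enumerate}
\item[(a)] If $f\geq0$ is bi-$K_L$-invariant, then convolution with $f$ on $L^2(L)$ has norm at most $\int_Lf\,\Xi_L$ (Herz's principle).
\item[(b)] A smooth unit vector $\xi$ in a tempered representation satisfies $|\langle g\xi,\xi\rangle|\leq\dim({\rm span}\,K_L\xi)\,\Xi_L(g)$, see \cite{CHH}.
\item[(c)] One has $\vol(K_LaK_L)\ll\vol(K_L)\delta_L(a)$ and $\Xi_L(a)\ll_\varepsilon\delta_L(a)^{-1/2+\varepsilon}$.
\end{enumerate}
For hyperspecial $K_L$ the constants in (c) depend only on $\dim L$ and $\varepsilon$. In general the same is true up to a bounded power of the residue cardinality. This follows from Macdonald's formulas \cite{Mac,Cas}. Indeed, by convexity and Weyl invariance $\Xi_L$ is at most the spherical function with real parameter $2\varepsilon\rho$. At this parameter and its Weyl conjugates, the denominators in Macdonald's formula are bounded away from zero in terms of $\varepsilon$.

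\begin{lemma}\label{local}
Let $v$ be special, let $\p$ be a finite place of norm $q$, and put $k={\rm ord}_\p Q(v)$ and $R=q^{k+1}$. Let $\xi$ be a $K_\p$-invariant unit vector in a tempered representation of $G(F_\p)$. Let $\psi$ be a smooth unit vector in a tempered representation of $H(F_\p)$. Then
$$\int_{H(F_\p)}\langle h\xi,\xi\rangle\langle h\psi,\psi\rangle\,dh\ll R^\varepsilon\vol(K_{H,\p}),$$
uniformly in $\p$, $v$, $\xi$ and $\psi$.
\end{lemma}

\emph{Proof.} We write $G$ and $H$ for the groups of $F_\p$-points. Let $K_G$ be the stabilizer of $\Lambda_\p$ in $G$, and let $M$, $K'$, $\Lambda'$ be as in Lemma \ref{lattice}. For $f\in L^1(H)$ let $\|f\|_*$ be the norm of convolution with $f$ on $L^2(H)$. Temperedness means that
\begin{equation}\label{weak}
\Bigl|\int_Hf(h)\langle h\psi,\psi\rangle\,dh\Bigr|\leq\|f\|_*.
\end{equation}
Clearly $\|f\|_*\leq\|f'\|_*$ whenever $|f|\leq f'$. By (b) we have $\langle h\xi,\xi\rangle\ll\Xi_G(h)$.

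The stabilizers $K_G$ and $K'$ of maximal lattices are special, and there is a Cartan decomposition $H=\bigsqcup_\mu K'a_\mu K'$, see \cite{Sat}. Here $\mu$ runs through the dominant elements of $\mathbb{Z}^s$, where $s\leq n$ is the split rank. The element $a_\mu$ is diagonal in a Witt basis of $M$, where it has valuations $\pm\mu_1,\dots,\pm\mu_s$, and it is trivial on the anisotropic kernel. If $\p$ splits in $E\neq F$, this is the Cartan decomposition of ${\rm GL}_n(F_\p)$. Put $|\mu|=\sum_i|\mu_i|$.

As a representation of $H$, the Lie algebra of $G$ is the sum of the Lie algebra of $H$, a copy of $W_\p$, and a trivial part. Hence
\begin{equation}\label{moduli}
q^{|\mu|}\delta_H(a_\mu)\leq\delta_G(a_\mu)\leq q^{O(|\mu|)}.
\end{equation}
Let $h\in K'a_\mu K'$. Its elementary divisors with respect to $\Lambda'$ are those of $a_\mu$. By Lemma \ref{lattice}, their valuations change by $O(k+1)$ when $\Lambda'$ is replaced with $\Lambda_\p$. So (c) and \eqref{moduli} give
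\begin{equation}\label{decay}
\Xi_G(h)\ll R^{O(1)}\delta_H(a_\mu)^{-1/2}q^{-|\mu|/3}.
\end{equation}
We split the integral at $|\mu|=A(k+1)$, where $A$ is a large constant.

\emph{The range $|\mu|>A(k+1)$.} By \eqref{weak}, \eqref{decay}, (a) and (c), the double coset of $a_\mu$ contributes
$$\ll R^{O(1)}\delta_H(a_\mu)^{-1/2}q^{-|\mu|/3}\vol(K'a_\mu K')\,\Xi_H(a_\mu)\ll R^{O(1)}q^{-|\mu|/4}\vol(K').$$
Lemma \ref{lattice} shows that $\vol(K')\leq R^{O(1)}\vol(K_{H,\p})$. The sum over this range is therefore $\ll R^{O(1)-A/5}\vol(K_{H,\p})$, where the $O(1)$ does not depend on $A$. We fix $A$ so that the exponent is negative.

\emph{The range $|\mu|\leq A(k+1)$.} This part of $H$ lies in a union $B$ of double cosets $K_GaK_G$ whose elementary divisors have valuations $O(k+1)$. There are $O((k+1)^{n+1})$ of them, and each has $\delta_G(a)\leq R^{O(1)}$. Let $f=\Xi_G\cdot1_B$, a function on $G$. By \eqref{weak} it suffices to bound $\|f|_H\|_*$.

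The function $f|_H$ is bi-invariant under $K_{H,\p}$. Hence $\|f|_H\|_*$ is $\vol(K_{H,\p})$ times the operator norm of the matrix
$$\bigl(f(y^{-1}y')\bigr)_{y,y'\in H/K_{H,\p}}.$$
Now $H/K_{H,\p}$ injects into $G/K_\p$. So this is a principal submatrix of the matrix with the same entries indexed by $y,y'\in G/K_\p$, which represents convolution with $f/\vol(K_\p)$ on $G$. By (a) and (c), the norm of the larger matrix is at most
$$\frac1{\vol(K_\p)}\int_B\Xi_G(g)^2\,dg\ll\sum_{K_GaK_G\subseteq B}\delta_G(a)^{2\varepsilon}\ll R^{O(\varepsilon)}.$$
These bounds are uniform in $\p$, because $K_\p=K_G$ is hyperspecial outside the fixed set $S$. Rescaling $\varepsilon$ completes the proof. \qed

\section{A restriction estimate}

We can now bound the mean square of $\phi$ over an orbit of $H$. Geometrically, the orbit $[H]g$ is a union of spheres of equal radius, centred at the special points in the genus of $v$.

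\begin{prop}\label{restriction}
Let $\pi$ be tempered and $v$ special. If $g\in G(F_\infty)$ satisfies $\dist(go,z_v)\leq2$, then
$$\int_{[H]}|\phi(hg)|^2\,dh\ll\cL_\eta(\pi)\,D^{\eta+\varepsilon}\lambda^{2\eta}.$$
\end{prop}

\emph{Proof.} Put $\Phi=\pi(g)\phi$. For an irreducible representation $\tau$ of $H_\infty$, let $m_\tau$ be the squared norm of the $\tau^\vee$-isotypic component of $\Phi$. Then $\sum_\tau m_\tau=1$. For $e\in\tau$, the integral of $\langle h\Phi,\Phi\rangle\langle he,e\rangle$ over $H_\infty$ is non-negative, since it is a multiple of the squared norm of the invariant part of $\Phi\otimes e$. Summing over an orthonormal basis of $\tau$ gives
\begin{equation}\label{arch}
\sum_e\int_{H_\infty}\langle h\Phi,\Phi\rangle\langle he,e\rangle\,dh=\vol(H_\infty)\frac{m_\tau}{\dim\tau}.
\end{equation}

Decompose $L^2([H])$ into irreducible subspaces $\sigma=\sigma_\infty\otimes\sigma_f$. In each $\sigma^{K_H}$ choose an orthonormal basis of pure tensors $\psi$. The restriction of $\Phi$ to $[H]$ is $K_H$-invariant, so Parseval's identity reads
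$$\int_{[H]}|\Phi|^2=\sum_\sigma\sum_\psi\Bigl|\int_{[H]}\Phi\psi\Bigr|^2.$$
We may assume $\cL_\eta(\pi)<\infty$, and then only tempered $\sigma$ contribute. We apply \eqref{period}, with Lemma \ref{local} at the finite places of $S_v$ and \eqref{arch} at infinity. The product of the numbers $R$ over these places is $O(D^2)$. Thus a representation with $\sigma_\infty\cong\tau$ contributes
$$\ll\cL_\eta(\pi)(D|\tau|)^\eta D^\varepsilon\,\nu\,\frac{m_\tau}{\dim\tau}\,\dim\sigma_f^{K_H}.$$
The sum of $\dim\sigma_f^{K_H}$ over all $\sigma$ with $\sigma_\infty\cong\tau$ is the multiplicity of $\tau$ in $L^2([H]/K_H)$. By \eqref{classes} this is at most $h_v\dim\tau$. Since $h_v\nu\ll1$ by Lemma \ref{volume}, we obtain
$$\int_{[H]}|\Phi|^2\ll\cL_\eta(\pi)D^{\eta+\varepsilon}\sum_\tau m_\tau|\tau|^\eta\leq\cL_\eta(\pi)D^{\eta+\varepsilon}\Bigl(\sum_\tau m_\tau|\tau|\Bigr)^\eta.$$
If $Y_j$ is an orthonormal basis of ${\rm Lie}\,H_\infty$, the last sum equals
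$$1+\sum_j\|\pi(\Ad(g^{-1})Y_j)\phi\|^2.$$
The group $g^{-1}H_\infty g$ fixes a point at distance at most $2$ from $o$. Hence the elements $\Ad(g^{-1})Y_j$ lie in a bounded set, and the sum is $O(\lambda^2)$ by Lemma \ref{mean}. \qed

\medskip

Combining this with Dirichlet's theorem, we reach an arbitrary point.

\begin{prop}\label{main}
Let $d\in\{1,2\}$, $n\geq2$ and $0<\eta\leq1$. Every Hecke cusp form with $\pi$ tempered satisfies
$$\|\phi|_\Omega\|_\infty\ll\bigl(1+\cL_\eta(\pi)\bigr)^{1/2}\,\lambda^{\frac{\dim X-2}4+\frac1{2n+2}+2\eta}.$$
\end{prop}

\emph{Proof.} The set $\Omega$ is covered by the images of finitely many sets $\mathcal{C}\times g_fK$ with $\mathcal{C}\subseteq G(F_\infty)$ compact. Replacing $\phi$ by $\pi(g_f)\phi$ and $K$ by $g_fKg_f^{-1}$ at the outset, we may assume $g_f=1$. So we have to bound $u(x)$, where $u=|\phi|^2$ is as in Lemma \ref{mean} and $x$ lies in a compact subset of $X$. For bounded $\lambda$, Lemma \ref{mean} gives $u(x)\ll1$. Let $\lambda$ be large, and put
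$$r=\lambda^{-1/2},\qquad Y=r^{-n/(n+1)}.$$
Choose $v$ and $a$ by Lemma \ref{dirichlet}, and let $t=\dist(x,z_v)$. Then $t\leq1$, and
\begin{equation}\label{sizes}
D\leq a^2\ll\lambda,\qquad1+t/r\ll Y/a.
\end{equation}

The ball of radius $r$ around $x$ lies in the shell
$$\mathcal{S}=\{y\in X:|\dist(y,z_v)-t|\leq r\}.$$
This shell is invariant under $H_\infty$ and has volume $\ll r(r+t)^{\dim X-1}$. For $y=gK_\infty\in\mathcal{S}$, Lemma \ref{volume} and Proposition \ref{restriction} give
$$\frac1{\vol(H_\infty)}\int_{H_\infty}u(hy)\,dh\ll\frac1\nu\int_{[H]}|\phi(hg)|^2\,dh\ll\cL_\eta(\pi)\,a^\kappa\lambda^{4\eta}.$$
We integrate this over $\mathcal{S}$ and apply Lemma \ref{mean} and \eqref{sizes}. The result is
$$u(x)\ll\cL_\eta(\pi)\,\lambda^{4\eta}\Bigl(\frac Ya\Bigr)^{\dim X-1}a^\kappa\ll\cL_\eta(\pi)\,\lambda^{4\eta}\,Y^\kappa,$$
where the last step uses $\kappa\geq\dim X-1$ and $a\ll Y$. Finally,
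$$Y^\kappa=\lambda^{\frac{dn}2-\frac n{n+1}}=\lambda^{\frac{\dim X-2}2+\frac1{n+1}}.$$
Taking square roots proves the proposition. \qed

\section{Completion of the proof of Theorems \ref{thm1} and \ref{thm2}}

By Proposition \ref{main}, it remains to show that
\begin{equation}\label{goal}
\cL(\pi,\sigma)\ll(\lambda D|\sigma_\infty|)^\varepsilon
\end{equation}
for all $v$ and $\sigma$. We use GRH only through Littlewood's estimates \cite[Theorem 5.19 and Corollary 5.20]{IK}. These concern an entire $L$-function of bounded degree and analytic conductor $\mathfrak{c}$ that satisfies GRH and has tempered local factors, and they state that
\begin{equation}\label{littlewood}
L(1/2)\ll\mathfrak{c}^\varepsilon,\qquad L(1)^{\pm1}\ll\mathfrak{c}^\varepsilon.
\end{equation}
Removing the Euler factors at the finite places of $S_v$ changes these values by a factor at most $O(D^\varepsilon)$.

The archimedean parameters of $\sigma$ are $O(|\sigma_\infty|)$. Those of $\pi$ are $O(\lambda^{O(1)})$. Indeed, by Lemma \ref{mean} the vector $\phi$ is an eigenvector, with eigenvalue $O(\lambda^2)$, of an elliptic Laplacian on $G(F_\infty)$. So each element of the centre of the enveloping algebra acts on it by a scalar of size $O(\lambda^{O(1)})$.

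\subsection{Unitary groups}

Assume the hypotheses of Theorem \ref{thm1}. Like \cite{BCZ}, we use base change and the local Langlands correspondence for unitary groups \cite{La,Mok,KMSW,CZ}. The condition at a split place enters through the following lemma.

\begin{lemma}\label{tempered}
If the left side of \eqref{period} is non-zero for some $\Phi$ and $\psi$, then $\sigma$ is tempered at all places.
\end{lemma}

\emph{Proof.} Let $\q$ be the split place at which $\pi$ is square-integrable. A non-zero period makes $\sigma_\q^\vee$ a quotient of the restriction of $\pi_\q$ from ${\rm GL}_{n+1}(F_\q)$ to ${\rm GL}_n(F_\q)$. For an essentially square-integrable representation, all irreducible quotients of this restriction are generic \cite{Ch}. Hence $\sigma_\q$ is generic.

The base change $\Sigma$ of $\sigma$ to ${\rm GL}_n(\A_E)$ is an isobaric sum of conjugate self-dual discrete automorphic representations, and it agrees with $\sigma_\q$ at a place above $\q$. Residual representations are not generic at any place, so all summands are cuspidal. Since $H_\infty$ is compact, each summand is regular algebraic after a twist by a conjugate self-dual character. Such representations are tempered at all finite places \cite{Ca}. Therefore all local parameters of $\sigma$ are tempered. \qed

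\medskip

We also need to know that the conductor of $\Sigma$ is polynomial in $D$.

\begin{lemma}\label{conductor}
Let $W'$ be a Hermitian space of dimension at most $n+1$ over $E_\p$, with a maximal lattice $M$. Let $\rho$ be an irreducible tempered representation of ${\rm U}(W')$ with a non-zero vector fixed by the principal congruence subgroup of $M$ of level $\p^\ell$, where $\ell\geq1$. Then the base change of $\rho$ has conductor exponent $O(\ell)$, uniformly in $\p$.
\end{lemma}

\emph{Proof.} For split $\p$ this is the standard bound for the conductor in terms of the level on a general linear group. Let $\p$ be non-split, of norm $q$. Let $U$ be the unitary group of the sum of $W'$ and a hyperbolic plane. Extend $M$ to a maximal lattice of this sum, and let $J\subseteq U$ be its principal congruence subgroup of level $\p^\ell$.

The representation of $U$ parabolically induced from $1\otimes\rho$ on $E_\p^\times\times{\rm U}(W')$ has a non-zero $J$-fixed vector. It embeds into a representation induced from a discrete series of a Levi subgroup. Let $\mathscr{O}$ be the family obtained by twisting this discrete series by unramified unitary characters. All members of $\mathscr{O}$ have the same restriction to $J$. The Plancherel formula, applied to the characteristic function of $J$, therefore gives
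$$\mu_{\rm Pl}(\mathscr{O})\leq\vol(J)^{-1}.$$

By the main results of \cite{BP}, the Plancherel density of $U$ is $|\gamma^*(0,\Ad)|$ divided by the order of a component group, and this order is bounded. Here $\gamma^*$ is the regularized adjoint $\gamma$-factor. The Haar measure in this statement comes from the trace form, so that $\vol(J)^{-1}\leq q^{O(\ell)}$.

The adjoint conductor exponent $b$ is constant on $\mathscr{O}$, and the $\varepsilon$-factor has absolute value $q^{b/2+O(1)}$. The quotient of $L$-factors in $\gamma^*$ is a non-zero rational function of the twisting character and of $q^{1/2}$, taken from a finite list that depends only on $n$. Hence $\mu_{\rm Pl}(\mathscr{O})\geq q^{b/2-O(1)}$, and so $b\ll\ell$. The adjoint representation of the parameter of $1\otimes\rho$ contains the parameter of $\rho$ induced from $E_\p$ to $F_\p$. Thus the conductor exponent of the latter parameter is at most $b$. \qed

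\medskip

Let $\Pi$ be the base change of $\pi$. It is cuspidal, because it is square-integrable at one place. By Lemmas \ref{lattice} and \ref{conductor}, the arithmetic conductors of $\Pi$ and $\Sigma$ are $O(1)$ and $O(D^{O(1)})$ respectively.

By Lemma \ref{tempered} we may assume that $\sigma$ is tempered. Scaling the form on $V$ by $Q(v)^{-1}$ does not change $G$ or $H$, and puts us in the setting of the Ichino--Ikeda formula for unitary groups \cite[Theorem 1.1.6.1]{BCZ}, \cite{BLZZ}. Outside $S_v$ all data are unramified, and the local integrals are evaluated in \cite[Theorem 2.12]{Ha}. Together these results state that \eqref{period} holds with equality if $\cL(\pi,\sigma)$ is replaced by the absolute value of
\begin{equation}\label{II}
c\prod_{i=1}^{n+1}L^{S_v}(i,\chi_{E/F}^i)\cdot\frac{L^{S_v}(1/2,\Pi\times\Sigma)}{L^{S_v}(1,\pi,\Ad)\,L^{S_v}(1,\sigma,\Ad)}.
\end{equation}
Here $\chi_{E/F}$ is the quadratic character of $E/F$, and $c$ is a power of $2$ bounded in terms of $n$.

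The Rankin--Selberg $L$-function in the numerator is entire. The adjoint $L$-functions are products of Asai $L$-functions without a pole at $s=1$ and Rankin--Selberg $L$-functions of distinct cuspidal summands. These are entire as well \cite{GS}. Their local factors can be computed from the Langlands parameters \cite{He}. Hence all $L$-functions in \eqref{II} have tempered local factors and analytic conductor $O((\lambda D|\sigma_\infty|)^{O(1)})$. Now \eqref{littlewood} gives \eqref{goal}, and Theorem \ref{thm1} follows.

\subsection{Surfaces}

Let $d=1$ and $n=2$. Then $G=B^\times/F^\times$ for a quaternion algebra $B$. Moreover $H=F_1^\times/F^\times$ for a quadratic extension $F_1/F$ of discriminant $O(D)$, whose character is $\chi_v$. Every $\sigma$ is a unitary Hecke character of $F_1$ and hence tempered. By Lemma \ref{lattice} its conductor is $O(D^{O(1)})$.

Let $\Pi$ be the base change to $F_1$ of the Jacquet--Langlands transfer of $\pi$. Waldspurger's formula \cite{Wa} (see also \cite{II}) states that \eqref{period} holds with equality for the constant
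$$c\,\frac{\zeta_F^{S_v}(2)\,|L^{S_v}(1/2,\Pi\otimes\sigma)|}{L^{S_v}(1,\pi,\Ad)\,L^{S_v}(1,\chi_v)},$$
where $c$ is absolute. Again \eqref{littlewood} gives \eqref{goal}, and Proposition \ref{main} gives the exponent $1/6$. Holomorphic forms are tempered by the theorems of Deligne and Blasius \cite{Bla}. This proves Theorem \ref{thm2}.

\end{document}
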